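# The divisor function in arithmetic progressions: closing the gap at $x^{2/3}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a fixed residue class, the divisor function is known to be equidistributed on average over moduli below $x^{2/3-\varepsilon}$, and over moduli between $x^{2/3+\varepsilon}$ and $x^{1-\varepsilon}$. In the gap, only moduli with suitable factorizations have been treated. We close the gap with a power saving, and prove the analogous estimate for $\mathrm{GL}(2)$ cusp forms. As an application we evaluate $\sum_{n\le x}\lambda_f(n)^2\tau(n+1)$ with a power-saving error term.

## 1. Introduction

Let $\tau$ be the divisor function. For $(a,q)=1$ put
$$\Delta(x;q,a)=\sum_{\substack{n\le x\\ n\equiv a\ (q)}}\tau(n)-\frac1{\varphi(q)}\sum_{\substack{n\le x\\ (n,q)=1}}\tau(n).$$
For a smooth function $W$ supported in $[1,2]$, define $\Delta_W(x;q,a)$ in the same way, with the weight $W(n/x)$ in place of the condition $n\le x$.

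### Previous results

Selberg (unpublished) and Hooley [Ho] deduced from Weil's bound that
$$\Delta(x;q,a)\ll x^\varepsilon(q^{1/2}+x^{1/3}).\tag{1.1}$$
This is nontrivial for $q\le x^{2/3-\varepsilon}$. Fouvry [Fo] proved equidistribution, for fixed $a$, on average over $x^{2/3+\varepsilon}\le q\le x^{1-\varepsilon}$. These results leave a gap around $x^{2/3}$.

Fouvry and Iwaniec [FI] covered the gap for moduli with a prescribed factorization. Individual estimates beyond $2/3$ are known for smooth moduli [Ir] and for prime powers [Kh, LSZ].

The strongest result I know for general moduli is due to Grimmelt and Merikoski [GM]. For $Q<x^{2/3+\varepsilon}$ they prove $\Delta(x;q,a)\ll x^{1-\varepsilon}(\log x)^{O(1)}/q$ for all but $O(\sqrt\varepsilon\,Q)$ moduli $q\in(Q,2Q]$. Their moduli need two small prime factors. So their result says nothing about prime moduli, and it gives no power saving for $\sum_q|\Delta(x;q,a)|$.

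### New results

**Theorem 1.** *For every $\delta>0$ there is $\eta>0$ such that*
$$\sum_{\substack{q\le Q\\ (q,a)=1}}|\Delta(x;q,a)|\ll_\delta x^{1-\eta}$$
*in each of the following ranges:*

*(i) $Q\le x^{7/10-\delta}$ and $0<|a|\le x^{1-\delta}$;*

*(ii) $Q\le x^{1-\delta}$ and $0<|a|\le x^{\eta}$.*

Thus the analogue for $\tau$ of the Elliott–Halberstam conjecture holds for a fixed residue class, with a power saving. In particular, $\tau$ has the expected distribution in the class $a$ modulo almost all primes of size $x^{2/3}$. We do not improve (1.1) for an individual modulus, and $a$ may not vary with $q$.

The main step is the following estimate across the gap. We write $q\sim Q$ for $Q<q\le 2Q$.

**Theorem 2.** *Let $x^{13/20}\le Q\le x^{7/10}$ and $0<|a|\le x/4$. Then*
$$\sum_{\substack{q\sim Q\\ (q,a)=1}}|\Delta_W(x;q,a)|\ll_{W,\varepsilon}x^{1+\varepsilon}\Big(\frac{Q^{10}}{x^7}\Big)^{1/92}.\tag{1.2}$$
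*Let $f$ be a holomorphic or Maass cuspidal newform of any level and nebentypus, with normalized Hecke eigenvalues $\lambda_f(n)$. Then*
$$\sum_{q\sim Q}\Big|\sum_{n\equiv a\ (q)}\lambda_f(n)W(n/x)\Big|\ll_{f,W,\varepsilon}x^{1+\varepsilon}\Big(\frac{Q^{10}}{x^7}\Big)^{1/62}.\tag{1.3}$$

At $Q=x^{2/3}$ the savings are $x^{1/276}$ and $x^{1/186}$.

The gap is also an obstacle in a shifted convolution problem of degree $4\times2$.

**Theorem 3.** *There is an absolute $\eta>0$ such that, for every Hecke–Maass cusp form $f$ for $\mathrm{SL}_2(\mathbb Z)$,*
$$\sum_{n\le x}\lambda_f(n)^2\tau(n+1)=c_1x\log x+c_0x+O_f(x^{1-\eta}),$$
*where $c_1>0$ and $c_0$ depend only on $f$.*

Power savings for a $\mathrm{GL}(3)$ cusp form against $\tau$ were obtained by Blomer and Li [BL] and improved by Hu and Lü [HL]. Walsh [Wa] expects his recent method to adapt to correlations of $\lambda_f(n)^2$, but it saves only a power of $\log x$. I know of no earlier power saving in Theorem 3. Its proof uses the main theorem of the preprint [BL]. Theorems 1 and 2 do not.

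### Method

We use the idea behind Theorem 1 of Sun [Su]. Jutila's circle method [Ju] lets one choose the moduli at which Voronoi summation is applied, and uniform cancellation in additive twists controls the error. Munshi [Mu] used this freedom to make the moduli factorable.

We regard $\sum_q\alpha_q\sum_\ell\lambda_f(a+q\ell)$ as a shifted convolution sum and take circle-method moduli $c=rst$ that are products of three primes. The factorization which earlier work required of $q$ is then supplied by $c$.

A first application of Cauchy's inequality, using $r$, just fails to be nontrivial at $Q=x^{2/3}$. A second, using $s$, gives the saving. This second step is a form of Heath-Brown's $q$-van der Corput method [HB], arranged as in Blomer and Milićević [BM].

Additive twists of $\tau$ do not cancel uniformly. In [BL, HL] this is handled by a second circle method. We instead split $\tau$ into a balanced part of mean zero, which behaves like a cusp form, and an unbalanced part, which the large sieve handles.

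### Conventions

Throughout, $x$ is large and $\varepsilon>0$ is small and fixed. We write $X\preccurlyeq Y$ for $X\ll_\varepsilon x^{O(\varepsilon)}Y$, with an absolute constant in the exponent. Put $e(z)=e^{2\pi iz}$, $e_c(z)=e(z/c)$ and
$$\mathrm{Kl}(m,n;c)=\sum_{\substack{b\bmod c\\ (b,c)=1}}e_c(m\bar b+nb).$$
Weil's bound is $|\mathrm{Kl}(m,n;c)|\le\tau(c)(m,n,c)^{1/2}c^{1/2}$. Fix a smooth $V\ge0$ supported in $[1/2,3]$ and equal to $1$ on $[1,2]$.

Our estimates are bounds for families of continuous linear functionals of $W$. By the uniform boundedness principle, a constant depending on $W$ may therefore be replaced by $O(\|W\|_{C^J})$, with $J$ depending only on the other fixed parameters.

## 2. A trilinear exponential sum

**Lemma 4.** *Let $t$ be an odd prime and put $\mathrm{kl}(z)=t^{-1/2}\mathrm{Kl}(z,1;t)$. For $i=1,2$ let*
$$\rho_i(k)=\kappa(k-u_i)(k^{-1}+w_i),\qquad \kappa,u_i\in\mathbb F_t^\times,\quad w_i\in\mathbb F_t.$$
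*If $\rho_2(u_1)\ne0$, then for all $z\in\mathbb F_t$,*
$$\sum_{k\in\mathbb F_t^\times}\mathrm{kl}(\rho_1(k))\,\mathrm{kl}(\rho_2(k))\,e_t(zk)\ll t^{1/2},$$
*with an absolute implied constant.*

*Proof.* Up to sign, $\mathrm{kl}$ is the trace function on $\mathbb G_m$ of a lisse sheaf $\mathcal K$ of rank $2$, pure of weight $0$. Its geometric monodromy group is $\mathrm{SL}_2$. Its local monodromy at $0$ is unipotent and nontrivial, and its Swan conductor at $\infty$ is $1$. See [Ka, Chapters 4, 7, 11].

Each $\rho_i$ has degree at most $2$ and a simple pole at $0$, so it is nonconstant. Since $\mathrm{SL}_2$ is connected, $\rho_i^*\mathcal K$ also has geometric monodromy group $\mathrm{SL}_2$. In particular it is geometrically irreducible.

Let $\mathcal L$ be the Artin–Schreier sheaf of $e_t(zk)$. The sheaf $\rho_1^*\mathcal K$ is ramified at $u_1$, while $\rho_2^*\mathcal K\otimes\mathcal L$ is lisse there. So these two irreducible sheaves are not geometrically dual. Hence $H_c^2$ of their tensor product vanishes on $\mathbb G_m\setminus\{\rho_1\rho_2=0\}$.

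The rank, the number of singularities and the Swan conductors are bounded, so $\dim H_c^1=O(1)$ by the Euler–Poincaré formula. Deligne's theorem [De] gives the estimate. The omitted points contribute $O(1)$. ∎

**Proposition 5.** *Let $S\ge2$, $T=S^2$ and $C=RST$. Assume*
$$2S\le R\le T/4,\qquad T^{1/3}\le K\le R,\qquad C\le Q\le CR.\tag{2.1}$$
*Let $\mathcal R,\mathcal S,\mathcal T$ be sets of primes $r\sim R$, $s\sim S$, $t\sim T$, and let $\mathcal C$ be the set of products $rst$. Let $A,B$ be integers coprime to every $c\in\mathcal C$. If $|\alpha_q|,|\beta_{k,c}|\le1$, then*
$$\mathcal B:=\sum_{c\in\mathcal C}\ \sum_{\substack{q\sim Q,\ 0<|k|\le K\\ (qk,c)=1}}\alpha_q\beta_{k,c}\,e_c(Ak\bar q+Bq\bar k)\ll CQ\Big(\frac KR+\frac{K^{3/2}RT\log T}{Q}\Big)^{1/2}.$$

*Proof.* The three sets of primes are disjoint by (2.1). Let $E_c(q)$ be the sum over $k$ of $\beta_{k,c}e_c(Ak\bar q+Bq\bar k)$, with $E_c(q)=0$ if $(q,c)>1$. Cauchy's inequality in $s,t,q$ gives
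$$|\mathcal B|^2\ll (ST)^2Q\max_{s,t}\sum_{r,r'\in\mathcal R}|\Sigma(r,r')|,\tag{2.2}$$
where
$$\Sigma(r,r')=\sum_qV(q/Q)E_{rst}(q)\overline{E_{r'st}(q)}.$$

*The terms $r=r'$.* Put $c=rst$. Since $c\ll Q$ and $K^2\le c$, positivity, periodicity and Weil's bound give
$$\Sigma(r,r)\ll\frac Qc\sum_{q\bmod c}|E_c(q)|^2\ll\frac Qc\sum_{k,k'}c^{1/2}(k-k',c)^{1/2}\ll QK.\tag{2.3}$$

*The terms $r\ne r'$.* Apply Poisson summation in $q$ modulo $d=rr'st$. Since $d\ge Q$, the weights of the dual frequencies $j$ satisfy
$$\frac Qd\sum_{j\in\mathbb Z}|\widehat V(jQ/d)|\ll1.$$

Fix $j$. By the Chinese remainder theorem, the complete sum attached to $k,k'$ is a product of four Kloosterman sums. The factor modulo $r$ is independent of $k'$. It is $O(R^{1/2})$, because its first argument $Ak\overline{st}$ is a unit. Similarly, the factor modulo $r'$ is independent of $k$ and is $O(R^{1/2})$. For $\{p,p'\}=\{s,t\}$ the factor modulo $p$ is
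$$\mathcal K_p(k,k')=\mathrm{Kl}\Big(\frac A{p'}\Big(\frac kr-\frac{k'}{r'}\Big),\ \frac1{p'}\Big(\frac B{kr}-\frac B{k'r'}+\frac j{rr'}\Big);\,p\Big),$$
with the fractions taken in $\mathbb F_p$.

We claim that, for any $1$-bounded sequences $\xi,\xi'$ supported on $0<|k|\le K$, $s\nmid k$,
$$\sum_{k,k'}\xi_k\xi'_{k'}\mathcal K_s(k,k')\mathcal K_t(k,k')\ll TK^{3/2}\log T.\tag{2.4}$$

The product of the two arguments of $\mathcal K_t(k,k')$ is
$$\rho_{k'}(k)=\frac{AB}{(rs)^2}(k-u_{k'})(k^{-1}+w_{k'}),\qquad u_{k'}=\frac{k'r}{r'},\quad w_{k'}=\frac1{r'}\Big(\frac jB-\frac r{k'}\Big).$$
Thus $\mathcal K_t(k,k')=t^{1/2}\mathrm{kl}(\rho_{k'}(k))$ unless both arguments vanish. If both vanish, then
$$k\equiv u_{k'},\qquad B(r'^2-r^2)+jrk'\equiv0\pmod t.$$
As $r\neq r'$ and $r+r'<t$, we have $t\nmid r'^2-r^2$. As $K<t$, only $O(1)$ pairs $(k,k')$ satisfy these congruences. We may therefore replace $\mathcal K_t(k,k')$ by $t^{1/2}\mathrm{kl}(\rho_{k'}(k))$ in (2.4), at a cost of $O(ST)=O(TK^{3/2})$.

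The factor $\mathcal K_s(k,k')$ depends on $k'$ only through its class $y$ modulo $s$. For each $k$, its first argument vanishes for just one $y$. Hence
$$\sum_k\sum_y|\mathcal K_s(k,y)|^2\ll KS^2.$$
By Cauchy's inequality in $(k,y)$, the square of the modified sum in (2.4) is
$$\ll TKS^2\sum_{\substack{0<|k_1|,|k_2|\le K\\ k_1\equiv k_2\ (s)}}\Big|\sum_{0<|k|\le K}\mathrm{kl}(\rho_{k_1}(k))\,\mathrm{kl}(\rho_{k_2}(k))\Big|.\tag{2.5}$$

For each $k_2$, the equation $\rho_{k_2}(u_{k_1})=0$ has at most two solutions $k_1$ modulo $t$, one of which is $k_2$. For these $O(K)$ pairs we bound the inner sum by $O(K)$. There are $O(K^2/S)$ other pairs, and for them Lemma 4 and completion give $O(T^{1/2}\log T)$. Since $T=S^2$, the expression (2.5) is $O(T^2K^3\log T)$. This proves (2.4).

It follows that $\Sigma(r,r')\ll RTK^{3/2}\log T$ for $r\ne r'$. Inserting this and (2.3) in (2.2) gives
$$|\mathcal B|^2\ll(ST)^2Q\big(RQK+R^3TK^{3/2}\log T\big),$$
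as required. ∎

## 3. Jutila's circle method

The next proposition isolates the two properties of a sequence that we need.

**Proposition 6.** *Fix an integer $D\ge1$. Let*
$$x^{13/20}\le Q\le x^{7/10},\qquad 1\le H\le Z,\qquad Z\ge x^\varepsilon,\qquad H^{30}Z^{62}\le x^7/Q^{10},$$
*and put $C=x^{1/2}HZ$. Let $g$ be a sequence supported in $[x,2x]$, and put $G(\alpha)=\sum_n g(n)e(n\alpha)$. Assume the following.*

*(a) $G(\alpha)\preccurlyeq x^{1/2}H$ for all real $\alpha$.*

*(b) For $C<c\le8C$, $(bD,c)=1$ and $|\theta|\le1/x$,*
$$G(b/c+\theta)=\sum_{|m|\le x^{1/20}}\gamma(m,c,\theta)\,e_c(m\overline{Db})+O(x^{-1}),$$
*where the coefficients do not depend on $b$ and satisfy*
$$\gamma(0,c,\theta)\preccurlyeq x^{1/2}H,\qquad\sum_{m\ne0}\max_c|\gamma(m,c,\theta)|\preccurlyeq C.$$

*Then, for $0<|a|\le x/4$,*
$$\sum_{q\sim Q}\Big|\sum_{n\equiv a\ (q)}g(n)\Big|\preccurlyeq\frac xZ.$$

*Proof.* **Parameters.** Put
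$$K=x^\varepsilon\frac{CQ}x,\qquad R=Z^2\frac{CQ}x,\qquad S=\Big(\frac x{QZ^2}\Big)^{1/3},\qquad T=S^2.$$
Then $RST=C$. The hypotheses give $Z\le x^{1/124}$. Hence $x^{0.09}<S<x^{0.12}$, $x^{0.15}\le K\le R$ and $C\le Q\le CR$. Also
$$R/T=HZ^{13/3}(Q^{10}/x^7)^{1/6}\le Z^{-6}.$$
So (2.1) holds. Finally,
$$\frac KR\preccurlyeq Z^{-2},\qquad\frac{K^{3/2}RT}Q\preccurlyeq H^{5/2}Z^{19/6}\Big(\frac{Q^{10}}{x^7}\Big)^{1/12}\le Z^{-2}.\tag{3.1}$$

**Choice of moduli.** Split each of the three sets of primes $r\sim R$, $s\sim S$, $t\sim T$ into $23$ nearly equal parts. Let $\mathcal C_i$ be the set of products $rst$ formed from the $i$th parts.

The nonzero integer $aq$ has at most $22$ prime factors exceeding $x^{0.09}$. So for each $q$ there is an $i$ such that $aq$ is coprime to every element of $\mathcal C_i$. It therefore suffices to fix $\mathcal C=\mathcal C_i$, with all elements coprime to $a$, and to bound
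$$\Omega=\sum_{q\sim Q}\alpha_q\sum_{n\equiv a\ (q)}g(n).$$
Here $|\alpha_q|\le1$, and $\alpha_q$ is supported on integers coprime to all $c\in\mathcal C$. We have $L:=\sum_{c\in\mathcal C}\varphi(c)\gg C^2(\log x)^{-3}$.

**The approximation.** Put
$$F(\alpha)=\sum_{q\sim Q}\alpha_q\sum_{n\equiv a\ (q)}V(n/x)e(-n\alpha),$$
so that $\Omega=\int_0^1FG$. Since $n\ne a$ on the support, the coefficient of $e(-n\alpha)$ is $O(\tau(n-a))\preccurlyeq1$. Jutila's approximation to the constant function $1$ is
$$I(\alpha)=\frac x{2L}\sum_{c\in\mathcal C}\sum_{\substack{b\bmod c\\ (b,c)=1}}\mathbf 1_{\|\alpha-b/c\|\le1/x}.$$

Its mean is $1$. Since $|\mathrm{Kl}(0,j;c)|\le(j,c)$, its $j$th Fourier coefficient for $j\ne0$ is
$$\ll L^{-1}C\,\tau(|j|)\min(1,x/|j|).$$
Parseval's identity gives $\|1-I\|_2\preccurlyeq x^{1/2}/C$. By (a),
$$\Big|\Omega-\int_0^1FGI\Big|\le\|G\|_\infty\|F\|_2\|1-I\|_2\preccurlyeq\frac{x^{3/2}H}C=\frac xZ.$$
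It remains to bound, uniformly for $|\theta|\le1/x$,
$$\frac1L\sum_{c\in\mathcal C}\sum_{\substack{b\bmod c\\ (b,c)=1}}F(b/c+\theta)\,G(b/c+\theta).\tag{3.2}$$

Insert (b). Its error term contributes $\preccurlyeq1$. For $m=0$ the sum over $b$ produces Ramanujan sums, so this term contributes
$$\preccurlyeq\frac{x^{1/2}H}{C^2}\sum_{1\le n\le3x}\ \sum_{c\le8C}(n,c)\preccurlyeq\frac xZ.$$

**The terms $m\neq 0$.** Write $n=a+q\ell$ and apply Poisson summation in $\ell$:
$$F(b/c+\theta)=e_c(-ab)\sum_{q\sim Q}\alpha_q\frac xq\sum_{k\equiv qb\ (c)}P\Big(\frac{kx}{qc}\Big),$$
where
$$P(\xi)=\int V(y)\,e\big(-\theta xy-\xi(y-a/x)\big)\,dy.$$
The function $P$ is Schwartz, uniformly in $a$ and $\theta$. So the terms $|k|>K$ are negligible.

Summing over $b$ sets $b\equiv k\bar q\pmod c$, with $(k,c)=1$. The contribution of a given $m\neq0$ to (3.2) is thus, up to a negligible error,
$$\frac1L\sum_{c\in\mathcal C}\gamma(m,c,\theta)\sum_{q\sim Q}\ \sum_{\substack{0<|k|\le K\\ (k,c)=1}}\alpha_q\frac xqP\Big(\frac{kx}{qc}\Big)e_c(-ak\bar q+m\bar Dq\bar k).$$

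The function $y\mapsto V(y)y^{-1}P(kx/(Qcy))$ has derivatives bounded uniformly in $k$ and $c$. Fourier inversion at $y=q/Q$ therefore separates $q$ from $(k,c)$ at bounded cost.

Since $0<|m|<S$, the integer $m$ is coprime to every $c\in\mathcal C$. Apply Proposition 5 with $A=-a$, and with $B\equiv m\bar D$ modulo every $c\in\mathcal C$. By (3.1) and (b), the sum over all $m\ne0$ is
$$\preccurlyeq\frac1{C^2}\cdot C\cdot\frac xQ\cdot\frac{CQ}Z=\frac xZ.\qquad∎$$

### Proof of (1.3)

Take $g(n)=\lambda_f(n)W(n/x)$, $H=1$ and $Z=(x^7/Q^{10})^{1/62}$. Let $D$ be the level of $f$. We use the Rankin–Selberg bound $\sum_{n\le y}|\lambda_f(n)|^2\ll y$. If $Z<x^\varepsilon$, the trivial estimate $\sum_n|g(n)|\tau(n-a)\preccurlyeq x$ suffices. Otherwise we verify (a) and (b).

Hypothesis (a) follows by partial summation from Wilton's bound $\sum_{n\le y}\lambda_f(n)e(n\alpha)\ll_f y^{1/2+\varepsilon}$, which is uniform in $\alpha$.

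For $(bD,c)=1$, the Voronoi formula [KMV, Theorem A.4] has the form
$$\sum_n\lambda_f(n)e_c(bn)w(n)=\sum_\pm\frac{\eta_\pm(c)}c\sum_{m\ge1}\overline{\lambda_f(m)}\,e_c(\mp m\overline{Db})\int_0^\infty w(y)\,\mathcal H_f^\pm\Big(\frac{4\pi\sqrt{my}}{c\sqrt D}\Big)dy.$$
Here $\eta_\pm(c)\ll_f1$ is independent of $b$, and $\mathcal H_f^\pm$ are the Bessel kernels of $f$.

Take $w(y)=W(y/x)e(\theta y)$ and put $M=C^2/x=Z^2\le x^{1/62}$. By the standard Bessel estimates [Su, Lemma 2], the integral is
$$\ll_N x(m/M)^{-1/2}(1+m/M)^{-N}$$
for every $N$. So the terms $m>x^{1/20}$ are negligible, $\gamma(0,c,\theta)=0$, and $\sum_m\max_c|\gamma(m,c,\theta)|\ll xM/C=C$. This is (b), and Proposition 6 gives (1.3). ∎

## 4. The divisor function

### A decomposition

Let $1\le Z\le x^{1/184}$. Choose a smooth even function $\Psi$ such that:

- $\Psi(y)=1$ for $|y|\le2\log Z+1$, and $\Psi(y)=0$ for $|y|\ge2\log Z+2$;
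- $\int\Psi=0$;
- $\Psi^{(j)}\ll_j\log x$ for all $j\ge0$.

It is obtained from a standard cutoff by subtracting a bump in each transition interval. Put
$$\psi(z)=\frac1{\log4}\int_{-\log2}^{\log2}\Psi(\log z+y)\,dy.\tag{4.1}$$
Then $\psi(z)=\psi(1/z)$ and $\int_0^\infty\psi(z)\,dz/z=0$. The function $\psi$ equals $1$ on a neighbourhood of $[Z^{-2},Z^2]$ and is supported in $[Z^{-2}/16,16Z^2]$.

For $u,v>0$ define the smooth functions
$$\Phi^\flat(u,v)=\psi(u/v)W(uv/x),\qquad\Phi^\sharp(u,v)=2\cdot\mathbf 1_{u<v}\,(1-\psi(u/v))W(uv/x).$$
Let $g^\flat(n)$ and $g^\sharp(n)$ be their sums over positive integers with $uv=n$. Then
$$\tau(n)W(n/x)=g^\flat(n)+g^\sharp(n).$$

On the support of $\Phi^\sharp$ we have $u\le2x^{1/2}/Z$. On the support of $\Phi^\flat$ we have
$$x^{1/2}/(4Z)\le u,v\le6x^{1/2}Z.\tag{4.2}$$
Changing variables to $uv$ and $u/v$ shows that
$$\iint\Phi^\flat(u,v)e(\theta uv)\,du\,dv=0\qquad\text{for all real }\theta.\tag{4.3}$$

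For compactly supported $w$ with total variation $\mathrm{Var}(w)$, Möbius inversion gives
$$\sum_{(v,q)=1}w(v)=\frac{\varphi(q)}q\int w+O\big(\tau(q)\mathrm{Var}(w)\big).\tag{4.4}$$
The function $u\mapsto\int\Phi^\flat(u,v)\,dv$ has integral zero and variation $\preccurlyeq x^{1/2}Z$. So for $q\le2x$,
$$\sum_{(u,q)=1}\int\Phi^\flat(u,v)\,dv\preccurlyeq x^{1/2}Z.\tag{4.5}$$

Define
$$\mathcal M(q)=\frac1q\sum_{(u,q)=1}\int\Phi^\sharp(u,v)\,dv.$$
Applying (4.4) in $v$ to both parts of the decomposition, and then (4.5), we obtain
$$\frac1{\varphi(q)}\sum_{(n,q)=1}\tau(n)W(n/x)-\mathcal M(q)\preccurlyeq\frac{x^{1/2}Z}q.\tag{4.6}$$

### The unbalanced part

**Lemma 7.** *For $1\le Q\le x$ and $0<|a|\le x$,*
$$\sum_{\substack{q\sim Q\\ (q,a)=1}}\Big|\Delta_W(x;q,a)-\sum_{n\equiv a\ (q)}g^\flat(n)\Big|\preccurlyeq\frac xZ+(xQ)^{1/2}.$$

*Proof.* By (4.6), it suffices to bound the sum over $q$ of $|\sum_{n\equiv a\,(q)}g^\sharp(n)-\mathcal M(q)|$.

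For each $u$ coprime to $q$, apply Poisson summation to $v\equiv a\bar u\pmod q$. The zero frequencies add up to $\mathcal M(q)$. By the reciprocity formula $e_q(ak\bar u)=e_u(-ak\bar q)e(ak/(uq))$, the frequency $k\ne0$ contributes
$$e_u(-ak\bar q)\,\frac x{uq}\int\Phi^\sharp(u,xy/u)\,e\Big(\frac{k(a-xy)}{uq}\Big)dy.$$

Restrict to $u\sim U$, where $1/2\le U\ll x^{1/2}/Z$. The integral is negligible unless $|k|\le K:=x^\varepsilon UQ/x$. Note that $K\preccurlyeq U$.

On a dyadic range $\pm k\sim K_1\le K$, the integral is a smooth function of $(u/U,q/Q,k/K_1)$. Its derivatives of order $j$ are $O_j(x^{(j+1)\varepsilon})$. Fourier inversion therefore separates the variables at a cost $\preccurlyeq1$. We are left with $x/(UQ)$ times sums of the form
$$\mathcal U=\sum_{u\sim U}\Big|\sum_{\substack{q\sim Q\\ (q,u)=1}}\ \sum_{1\le k\le K}\alpha_q\beta_k\,e_u(\pm ak\bar q)\Big|,\qquad|\alpha_q|,|\beta_k|\le1.$$

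Sort the terms by $d_0=(a,u)$ and $d=(k,u/d_0)$, and write $u=d_0dh$. The exponential becomes $e_h(\pm(a/d_0)(k/d)\bar q)$, whose argument is a unit modulo $h$. Expand it in Dirichlet characters modulo $h$. A character of conductor $h_0$, where $h=h_0h_1$, has coefficient at most $h_0^{1/2}/\varphi(h)$ in absolute value.

Fix $d_0,d,h_1$, and absorb the coprimality conditions involving them into $\alpha$ and $\beta$. Consider $h_0\sim Y$, where $1/2\le Y\ll U/d$. By Cauchy's inequality and the multiplicative large sieve [IK, Theorem 7.13], these conductors contribute
$$\preccurlyeq\frac1{h_1Y^{1/2}}\big(Y+Q^{1/2}\big)\Big(Y+\sqrt{K/d}\Big)\sqrt{QK/d}\ \preccurlyeq\ \frac{(QKU)^{1/2}}{dh_1}\big(U+Q^{1/2}\big).$$
This includes the conductor $h_0=1$.

Summing over $Y$, over $d,h_1\le2U$ and over $d_0\mid a$ gives $\mathcal U\preccurlyeq(QKU)^{1/2}(U+Q^{1/2})$. Hence
$$\frac{x}{UQ}\,\mathcal U\preccurlyeq x^{1/2}(U+Q^{1/2})\ll\frac xZ+(xQ)^{1/2}.\qquad∎$$

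### The balanced part

**Lemma 8.** *The sequence $g^\flat$ satisfies hypotheses (a) and (b) of Proposition 6, with $D=1$, $H=Z$ and $C=x^{1/2}Z^2$.*

*Proof.* For $(b,c)=1$, Poisson summation in $u$ and $v$ gives
$$G(b/c+\theta)=\frac1c\sum_{m_1,m_2\in\mathbb Z}e_c(-\bar bm_1m_2)\,\mathcal J(m_1,m_2),\tag{4.7}$$
where
$$\mathcal J(m_1,m_2)=\iint\Phi^\flat(u,v)\,e\Big(\theta uv-\frac{m_1u+m_2v}c\Big)du\,dv.$$
By (4.3), $\mathcal J(0,0)=0$.

*Hypothesis (a).* Let $Y=12x^{1/2}Z$. By Dirichlet's theorem, write $\alpha=b/c+\theta$ with $(b,c)=1$, $c\le Y$ and $|\theta|\le1/(cY)$.

Suppose first that $c>x^{1/2-\varepsilon}/Z$. Partial summation in $v$ and Vinogradov's lemma [IK, Lemma 13.7] give
$$G(\alpha)\preccurlyeq\sum_{u\le Y}\min\big(x/u,\|u\alpha\|^{-1}\big)\preccurlyeq x/c+Y+c\preccurlyeq x^{1/2}Z.$$

Suppose now that $c\le x^{1/2-\varepsilon}/Z$. By (4.2), $|\theta u|$ and $|\theta v|$ are at most $1/(2c)$ on the support. If $|m_1|\ge\max(1,|m_2|)$, the phase is linear in $u$, with slope at least $|m_1|/(2c)$ in absolute value. Each integration by parts in $u$ gains a factor
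$$\ll \frac{cZ}{|m_1|x^{1/2}}\le\frac{x^{-\varepsilon}}{|m_1|}.$$
The case $|m_2|>|m_1|$ is symmetric. So (4.7) is negligible.

*Hypothesis (b).* Let $C<c\le8C$ and $|\theta|\le1/x$. Partition $\Phi^\flat$ smoothly into $O(\log x)$ pieces with $u\asymp U_1$, $v\asymp U_2$ and $U_1U_2\asymp x$. For each piece and every $N$,
$$\frac1c\,\mathcal J(m_1,m_2)\ll_N\frac{x\log x}C\Big(1+\frac{|m_1|U_1}C\Big)^{-N}\Big(1+\frac{|m_2|U_2}C\Big)^{-N}.$$

We have $1\ll C/U_i\ll Z^3\le x^{3/184}$. So we may restrict to $|m_i|\le x^{1/40}$, and we group the terms by $m=-m_1m_2$. The majorant does not depend on $c$. Its sum over all $m_1,m_2$ is $\preccurlyeq xC/(U_1U_2)\ll C$. Its sum over $m_1m_2=0$ is $\preccurlyeq x/U_1+x/U_2\ll x^{1/2}Z$. ∎

### Proof of (1.2)

Take $H=Z=(x^7/Q^{10})^{1/92}$, which is at most $x^{1/184}$. If $Z<x^\varepsilon$, the trivial bound $\preccurlyeq x$ suffices. Otherwise Lemmas 7 and 8 and Proposition 6 bound the sum by $\preccurlyeq x/Z+x^{17/20}\ll x/Z$. This completes the proof of Theorem 2. ∎

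## 5. Proof of Theorem 1

Above the gap we need a power-saving form of Fouvry's theorem. We derive it from a theorem of Drappeau. Put
$$\mathfrak u_R(n;u)=\frac1{\varphi(u)}\sum_{\substack{\chi\bmod u\\ \operatorname{cond}\chi>R}}\chi(n).$$

**Lemma 9** ([Dr, Theorem 5.1], with $a_2=1$). *For every sufficiently small $\nu>0$ there is $\kappa>0$ with the following property. Let $X=MN$, let $a\neq0$, and suppose that*
$$X^\nu\le N\le U^{2/3-\nu},\qquad X^{1/4}\le U\le X^{1/2+\kappa},\qquad 1\le R\le X^\kappa,\qquad|a|\le X^\kappa.$$
*Then, for $|\alpha_m|,|\beta_n|\le1$,*
$$\sum_{\substack{u\sim U\\ (u,a)=1}}\sum_{m\sim M}\sum_{n\sim N}\alpha_m\beta_n\,\mathfrak u_R(mn\bar a;u)\ll_\nu X(\log X)^{O(1)}R^{-1}.$$

**Lemma 10.** *For every $\delta>0$ there is $\sigma>0$ such that, for $x^{0.69}\le Q\le x^{1-\delta}$ and $0<|a|\le x^\sigma$,*
$$\sum_{\substack{q\sim Q\\ (q,a)=1}}|\Delta_W(x;q,a)|\preccurlyeq x^{1-\sigma}.$$

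*Proof.* Take $Z=R=x^\sigma$, with $\sigma$ small in terms of $\delta$. By Lemma 7, it suffices to bound $\sum_q\alpha_q\sum_{n\equiv a\,(q)}g^\flat(n)$ for $1$-bounded $\alpha_q$ supported on $q\sim Q$, $(q,a)=1$.

In the definition of $g^\flat(n)$, write the first factor of $n$ as $du$, where $d$ is its greatest common divisor with $a$. Put $a=da'$. Since $(q,a)=1$, we have $n=a+dq\ell$ for an integer $\ell\asymp x/(dQ)$. Thus
$$\sum_{n\equiv a\ (q)}g^\flat(n)=\sum_{d\mid a}\ \sum_{(u,a')=1}\ \sum_{q\ell\equiv-a'\ (u)}\Phi^\flat\Big(du,\frac{a'+q\ell}u\Big).$$
Detect the congruence with Dirichlet characters modulo $u$.

*The principal character.* By (4.4) in $\ell$, its contribution for a given $q$ is
$$\frac1q\sum_{(u,q)=1}\int\Phi^\flat(u,v)\,dv$$
up to an error $\preccurlyeq1$. Here we have recombined $du$ into one variable. By (4.5), the total over $q$ is $\preccurlyeq x^{1/2}Z+Q$.

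*Conductors in $(1,R]$.* There are at most $R^2$ such characters modulo $u$, and each has partial sums $O(\tau(u)R)$. Partial summation in $\ell$ bounds their total contribution by $\preccurlyeq QR^3$.

*Conductors exceeding $R$.* By (4.1), the weight equals
$$\psi\Big(\frac{d^2u^2}n\Big)W\Big(\frac nx\Big)=\frac1{\log2}\int_0^\infty\mathbf 1_{u\sim U}\,\Psi\Big(\log\frac{2d^2U^2}n\Big)W\Big(\frac nx\Big)\frac{dU}U,$$
where $n=a+dq\ell$. Only $x^{1/2}/(dZ)\ll U\ll x^{1/2}Z/d$ contribute.

For fixed $d$ and $U$, Mellin inversion in $dq\ell/x$ separates $q$ and $\ell$ at a cost $O(\log x)$. Split $\ell$ into $O(1)$ dyadic ranges $\ell\sim N$, where $x^{\delta-\sigma}\ll N\ll x^{0.31}$. Choose $\nu$ small in terms of $\delta$, and then $\sigma$ small in terms of $\nu$ and $\kappa$. Lemma 9 then applies with $M=Q$, $X\asymp x/d$ and residue $-a'$. These characters contribute $\preccurlyeq x/R$.

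For $\sigma\le\delta/4$, each of the three contributions is $\preccurlyeq x^{1-\sigma}$, and so is the error in Lemma 7. ∎

We now prove Theorem 1. By (1.1) and partial summation, the moduli $q\le x^{13/20}$ contribute $\preccurlyeq x^{59/60}$ to $\sum_q|\Delta_W|$. Combine this with Theorem 2 and Lemma 10. For each $\delta>0$ we obtain $\eta_0>0$ and $J$ such that
$$\sum_{\substack{q\le Q\\ (q,a)=1}}|\Delta_W(x;q,a)|\ll_\delta\|W\|_{C^J}\,x^{1-\eta_0}\tag{5.1}$$
holds in range (i), and in range (ii) for $|a|\le x^{\eta_0}$.

To remove the weight, let $\sigma>0$ be small. Approximate $\mathbf 1_{[1,x]}(n)$ by a sum of $O(\log x)$ functions $W_i(n/x_i)$, where $x^{1-\sigma}\ll x_i\le x$, each $W_i$ is supported in $[1,2]$, and $\|W_i\|_{C^J}\ll x^{\sigma J}$. We can arrange that the difference is bounded and supported on $O(x^{1-\sigma})$ integers in $[1,x]$.

Each such integer $n\ne a$ lies in at most $\tau(|n-a|)$ of the progressions. So the difference contributes $\preccurlyeq x^{1-\sigma}+Q$. Apply (5.1), with $\delta/2$ in place of $\delta$, to each $W_i$. For $\sigma$ sufficiently small in terms of $\delta$, $\eta_0$ and $J$, Theorem 1 follows. ∎

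## 6. Proof of Theorem 3

Write $\lambda=\lambda_f$, and let $A(m)$ be the coefficients of $L(s)=L(s,\mathrm{sym}^2f)$. By [GJ] these are the Hecke eigenvalues of a cusp form for $\mathrm{SL}_3(\mathbb Z)$. The Hecke relations give
$$\lambda(n)^2=\sum_{q\mid n}\lambda(q^2),\qquad\lambda(q^2)=\sum_{d^2m=q}\mu(d)A(m).$$
Rankin–Selberg theory gives $\sum_{m\le y}|A(m)|^2\ll y^{1+\varepsilon}$. The same bound follows for $\sum_{q\le y}|\lambda(q^2)|^2$ and for $\sum_{n\le y}\lambda(n)^4$.

Blomer and Li [BL, Theorem 1] prove that, for smooth $W_0,W_1$ supported in $[1,2]$,
$$\sum_{n-bm=1}A(m)\tau(n)W_0(n/x)W_1(bm/x)\ll x^{41/42+\varepsilon},$$
uniformly in the integer $b\ge1$. Hence
$$\sum_mA(m)\tau(bm+1)w(bm/x)\preccurlyeq x^{41/42},\tag{6.1}$$
uniformly in $b$ and in smooth $w$ supported in $[1/2,3]$ with $w^{(j)}\ll_j1$. To see this, split $w$ into $O(1)$ pieces of short support, rescale $x$, and take $W_0=1$ near the support of each piece. Uniformity in $w$ follows from the remark in the conventions.

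Consider
$$\sum_n\lambda(n-1)^2\tau(n)W(n/x)=\sum_q\lambda(q^2)\sum_{n\equiv1\ (q)}\tau(n)W(n/x).\tag{6.2}$$
Put $\delta=1/126$ and $Q_0=x^{1-\delta}$. Let $\omega$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Split the sum over $q$ using the weights $\omega(q/Q_0)$ and $1-\omega(q/Q_0)$.

**Large $q$.** Write $q=d^2m$ and $n=1+\ell d^2m$, so that $\ell\le2x^\delta$. The terms with $d>x^\delta$ contribute
$$\preccurlyeq\sum_{\ell\le2x^\delta}\sum_{d>x^\delta}\frac x{\ell d^2}\preccurlyeq x^{1-\delta}.$$
For $d\le x^\delta$, apply (6.1) with $b=\ell d^2$ and
$$w(y)=W(y+1/x)\big(1-\omega(xy/(\ell Q_0))\big).$$
These terms contribute $\preccurlyeq x^{41/42+2\delta}=x^{1-\delta}$.

**Small $q$.** For $q\le2Q_0$ we have trivially $\Delta_W(x;q,1)\preccurlyeq x/q$. By Cauchy's inequality and (5.1) in range (ii),
$$\sum_{q\le2Q_0}|\lambda(q^2)\Delta_W(x;q,1)|\preccurlyeq\Big(x\sum_{q\le2Q_0}\frac{|\lambda(q^2)|^2}q\Big)^{1/2}x^{(1-\eta_0)/2}\preccurlyeq x^{1-\eta_0/2}.$$

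So we may replace the inner sum in (6.2) by its mean over the reduced classes. Mellin inversion with $\zeta(s)^2\prod_{p\mid q}(1-p^{-s})^2$ shows that this mean is
$$\frac1q\sum_{d\mid q}\frac{\mu(d)}d\int W(y/x)(\log y+2\gamma_0-2\log d)\,dy+O(x^{1/2+\varepsilon}/q),$$
where $\gamma_0$ is Euler's constant.

To sum this over $q$, let $L_p$ be the Euler factors of $L$, and put
$$\mathcal D(s,z)=\sum_q\frac{\lambda(q^2)}{q^s}\sum_{d\mid q}\frac{\mu(d)}{d^{1+z}}=L(s)\prod_p\Big((1-p^{-1-z})(1-p^{-2s})+\frac{p^{-1-z}}{L_p(s)}\Big).$$
The function $L$ is entire and has polynomial growth in vertical strips. Since $A(p)\ll p^{1/2}$, the product converges absolutely and uniformly for $\Re s\ge3/4$, $|z|\le1/10$. A contour shift gives, uniformly for $|z|\le1/10$,
$$\sum_q\frac{\lambda(q^2)}q\,\omega(q/Q_0)\sum_{d\mid q}\frac{\mu(d)}{d^{1+z}}=\mathcal D(1,z)+O(Q_0^{-1/4}).$$
By Cauchy's integral formula we may differentiate this at $z=0$.

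Therefore, for an absolute $\eta_1>0$, the sum (6.2) equals
$$\int W(y/x)\big(c_1(\log y+2\gamma_0)+2\,\partial_z\mathcal D(1,0)\big)\,dy+O\big(\|W\|_{C^J}x^{1-\eta_1}\big),\tag{6.3}$$
where
$$c_1=\mathcal D(1,0)=L(1,\mathrm{sym}^2f)\prod_p\Big(\Big(1-\frac1p\Big)\Big(1-\frac1{p^2}\Big)+\frac1{pL_p(1)}\Big)>0.$$

**Removing the weight.** Proceed as in Section 5. By the fourth-moment bound for $\lambda$ and Cauchy's inequality, the $O(x^{1-\sigma})$ exceptional integers contribute $\preccurlyeq x^{1-\sigma/2}$. Taking $\sigma$ small in terms of $\eta_1$ and $J$ gives the asymptotic formula with a power saving.

As obtained from the uniform boundedness principle, $J$ in (6.3) could depend on $f$. An absolute $J$ is admissible because, both here and in [BL], the weight enters only through a number of integrations by parts that is determined by $\varepsilon$, and $\varepsilon$ may be fixed absolutely. Hence $\eta$ is absolute. ∎
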